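# Stable classification of knotted surfaces by quandle homotopy invariants

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the knot quandle and the quandle homotopy invariant classify oriented linked surfaces in the 4-sphere up to connected sum with unknotted tori, and that all their possible values are realized. We extend the classification to closed surfaces, orientable or not, in any closed 4-manifold. As an application, topologically isotopic surfaces in a compact 4-manifold become smoothly isotopic after adding unknotted tori, with no condition on fundamental groups. As another application, the stable triple point number equals the length of the fundamental class in quandle homology.

## 1 Introduction

The knot quandle of Joyce [Joy] and Matveev [Mat] determines a classical knot up to taking the mirror image with reversed orientation. Fenn, Rourke and Sanderson associated with a link a class in the second homotopy group of its rack space, and announced that the rack and this class form a complete invariant [FRS, §0]. Eisermann [Eis] proved a homological version for knots. For oriented surfaces in $S^4$, quandle cocycle invariants were defined in [CJKLS, CEGS]. Nosaka [N1] introduced the quandle homotopy invariant, which is universal among them, and computed the group $\pi_3^Q(BX)$ that contains it for many finite quandles $X$.

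In contrast to the classical case, it has not been clear how much of a surface such invariants determine. Tanaka [Tan] showed that the knot quandle and its fundamental homology class are not a complete invariant, even when the genus is fixed. Moreover, none of these invariants changes under connected sum with an unknotted torus. We call two surfaces *stably isotopic* if they become smoothly isotopic after finitely many such sums.

In this paper, we show that stable isotopy is exactly the relation detected by the quandle homotopy invariant. Let $Q(F)$ be the knot quandle of a linked surface $F$, and let $\xi(F)\in\pi_3^Q(BQ(F))$ be the homotopy invariant of its identity coloring. Our main result (Theorem 3.1) is that $F\mapsto (Q(F),\xi(F))$ gives a bijection

$$\frac{\{\text{oriented linked surfaces in }S^4\}}{\text{stable isotopy}}\ \longleftrightarrow\ \frac{\{(X,\xi)\mid X\text{ a finitely presented quandle},\ \xi\in\pi_3^Q(BX)\}}{\text{isomorphism}}.$$

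Every computation of $\pi_3^Q(BX)$ thereby becomes a classification of surfaces. The zero class corresponds to ribbon surfaces (Corollary 3.2). The closest earlier result known to us is that of Winter [Win], who proved that connected ribbon surfaces with isomorphic quandles are stably isotopic.

Next, we extend the classification to closed surfaces in any closed 4-manifold $M$, with no orientability assumption (Theorem 3.5). The invariant is now the homotopy class of a map from $M$ to a space built from the knot group and its peripheral subgroups. This is an analogue, for embedded surfaces, of Kreck's stable classification of 4-manifolds [Kre]. For example, 2-twist spun two-bridge knots are stably isotopic if and only if the corresponding lens spaces are orientation-preservingly homotopy equivalent. It follows that an unknotted torus cannot always be cancelled from a connected sum (Corollary 3.7).

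In another direction, we prove the analogue of Wall's stabilization theorem: topologically isotopic surfaces in any compact 4-manifold are stably isotopic (Theorem 3.6). Baykur and Sunukjian [BS], extending [HK], showed that such surfaces become smoothly isotopic after adding 1-handles, which may change the knot group. They obtained unknotted handles under a hypothesis on the fundamental group, which covers cyclic knot groups. Theorem 3.6 removes that hypothesis. (For the different operation of stabilizing $M$ by $S^2\times S^2$, see [GOP].)

As a further application, we determine the triple point number up to stabilization. Satoh and Shima [SS] bounded triple point numbers from below by lengths of quandle 3-cycles. We show that the universal form of this bound is stably sharp (Theorem 3.3).

The proofs combine two known tools: the Morse theory of embedded cobordisms, used as in [BS], and the classification of 1-handles by Boyle [Boy] and Kamada [Kam]. The new point is to color the cobordism by the knot quandle itself. The two ends of every 1-handle then have the same color, and we show that this forces the handles to be trivial once the local minima and maxima have been absorbed. We obtain no general bound on the number of tori needed.

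In §2, we review colorings and the quandle homotopy invariant, and construct a classifying space. In §3, we state the theorems and derive corollaries. In §4, we prove a criterion for stable isotopy. The theorems on $S^4$ are proved in §5, and those on general 4-manifolds in §6.

**Conventions** Manifolds, submanifolds and isotopies are smooth unless called topological, and isotopies fix the boundary. We write $I=[0,1]$, and $M$ is a compact connected 4-manifold. A *surface* in $M$ is compact and properly embedded, and need not be connected. A *linked surface* is an oriented surface in $S^4$. A *trivial stabilization* of a surface is the result of finitely many connected sums with the pair $(S^4,T)$, on any components, where $T$ is the unknotted torus. Thus two surfaces are stably isotopic if they have isotopic trivial stabilizations.

## 2 Colorings and quandle homotopy invariants

We work in either of two settings. In the *co-oriented setting*, all submanifolds have oriented normal bundles, and all constructions respect these orientations. In the *unoriented setting*, nothing is assumed about orientability. Linked surfaces are always treated in the co-oriented setting.

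### 2.1 Review of augmented quandles and of colorings

An *augmented quandle* [Joy] is a triple $\mathbf X=(X,G,\epsilon)$ consisting of a group $G$, a right $G$-set $X$ and a map $\epsilon:X\to G$, such that
$$\epsilon(xg)=g^{-1}\epsilon(x)g,\qquad x\,\epsilon(x)=x .$$
Then $x*y=x\,\epsilon(y)$ makes $X$ a quandle. In the unoriented setting, we also require a $G$-equivariant involution $x\mapsto\bar x$ with $\epsilon(\bar x)=\epsilon(x)^{-1}$. Morphisms preserve all of this structure. Any quandle $X$ is augmented by its associated group $\mathrm{As}(X)=\langle e_x\mid e_y^{-1}e_xe_y=e_{x*y}\rangle$.

Put $G^\pm=G$ in the co-oriented setting. In the unoriented setting, put $G^\pm=G\times\{\pm1\}$, where $-1$ acts on $X$ by the involution. We say that $\mathbf X$ is of *finite type* if $G$ is finitely presented and $G^\pm$ acts with finitely many orbits and finitely generated stabilizers.

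Let $W$ be a compact proper submanifold of codimension two in a compact connected manifold, and let $E$ be its exterior. Let $\mathrm{Fr}(W)$ be the bundle of orthonormal normal frames, where we take only positive frames in the co-oriented setting. The first vector of a frame defines a map $\mathrm{Fr}(W)\to E$. A *noose* is a frame together with a path in $E$ from its image to the base point.

The group $G(W)=\pi_1(E)$ acts on the set $Q(W)$ of homotopy classes of nooses. Each noose $x$ determines an oriented meridian $\epsilon(x)\in G(W)$. In the unoriented setting, $\bar x$ is obtained by reversing the second vector. This defines an augmented quandle $\mathbf Q(W)$. It is of finite type, since its orbits correspond to the components of $W$ and its stabilizers are images of the fundamental groups of the normal circle bundles.

An *$\mathbf X$-coloring* of $W$ is a morphism $c:\mathbf Q(W)\to\mathbf X$. We call it *bijective* if it is an isomorphism, that is, bijective on both the quandle and the group. Changing the base point changes $c$ by conjugation in $G$. Up to conjugation, a coloring is the same as an isomorphism class of the following data:

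- a principal $G$-bundle $\widetilde E\to E$;
- a locally constant $G^\pm$-equivariant function $\sigma:\widetilde E\times_E\mathrm{Fr}(W)\to X$ such that the monodromy of the oriented meridian at each point $z$ is $\epsilon(\sigma(z))$.

The color of a noose is the value of $\sigma$ at the point obtained by lifting its path. Such data can be glued, which gives the van Kampen theorem for $\mathbf Q$ (cf. [Joy]).

A *cobordism* between surfaces $F_0,F_1\subset M$ with $\partial F_0=\partial F_1$ is a proper 3-dimensional submanifold $W\subset M\times I$ that has ends $F_0,F_1$ and meets $\partial M\times I$ in $\partial F_0\times I$. Two colored surfaces are *cobordant* if their colorings extend, up to conjugation, over some cobordism.

For co-oriented $W$ in $S^4$ or $S^4\times I$, we have $G(W)=\mathrm{As}(Q(W))$ [FR, §3]. A coloring by $(X,\mathrm{As}(X))$ is then just a quandle homomorphism $Q(W)\to X$, or equivalently an $X$-coloring of the sheets of a diagram.

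### 2.2 Review of the quandle homotopy invariant

The rack space $BX$ of a quandle $X$ has one $n$-cube for each element of $X^n$. A *diagram without branch points* in a manifold $V$ is a self-transverse co-oriented immersed hypersurface whose sheets are ordered by height at multiple points. An $X$-coloring of it defines a map $V\to BX$, which sends a small cube around each $n$-fold point onto the $n$-cube labeled by the colors there. We use the following transversality theorem [FRS, §§2–3].

> **(T)** Let $V$ be compact. A map $V\to BX$ that is given by a colored diagram on $\partial V$ is homotopic, relative to $\partial V$, to the map of a colored diagram. If the map takes values in the 2-skeleton, the diagram can be chosen without triple points.

For the *quandle space* $B^QX$ we use the cell description of [N1, §2.2]; cells of dimension above four play no role. It is obtained from $BX$ by attaching the following *branch cells*.

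- For $a\in X$, attach a 3-cell by the link of a branch point colored $a$. This link is a one-crossing diagram in $S^2$, with crossing label $(a,a)$. A surface diagram with branch points now also defines a map, which sends a neighborhood of each branch point onto such a cell.
- For $a,b\in X$, attach two 4-cells by the diagrams in $\partial(D^3\times I)$ of the Roseman moves that pass a branch point under or over a sheet. These diagrams have two branch points and one triple point, labeled $(a,a,b)$ and $(a,b,b)$ respectively.

The group $\pi_3^Q(BX)$ is the image of $\pi_3(BX)\to\pi_3(B^QX)$. A diagram in $S^3$ of an $X$-colored linked surface $(F,c)$ defines a class $\Xi(F,c)\in\pi_3(B^QX)$. By [N1, §§2.2 and 2.4], this class lies in $\pi_3^Q(BX)$ and is invariant under isotopy and under conjugation of $c$. These facts do not use finiteness of $X$. We put
$$\xi(F)=\Xi(F,\mathrm{id})\in\pi_3^Q(BQ(F)),$$
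so that $\Xi(F,c)=c_*\xi(F)$. For finite $X$, the invariant $\Xi_X(F)\in\mathbb Z[\pi_3^Q(BX)]$ of [N1] is the formal sum of the $\Xi(F,c)$ over all homomorphisms $c:Q(F)\to X$.

We also need a homological version. Put $G=\mathrm{As}(X)$. The cubes of the universal covering of $BX$ are labeled by $(g;x_1,\dots,x_n)\in G\times X^n$. The quandle complex $C^Q_*(X;\mathbb Z[G])$ is its cellular complex modulo the *degenerate* cubes, which are those with $x_i=x_{i+1}$ for some $i$. Let $\widetilde B$ be the universal covering of $B^QX$. Killing the degenerate cubes and the branch cells gives a chain map $\kappa:C_*(\widetilde B)\to C_*^Q(X;\mathbb Z[G])$. For $X=Q(F)$, the *fundamental class* is
$$[F]=\kappa_*\mathfrak H(\xi(F))\in H_3^Q(X;\mathbb Z[G]),$$
where $\mathfrak H$ is the Hurewicz homomorphism of $\widetilde B$. It is represented by the signed sum of the labels of the triple points of any diagram. Its *length* $\|[F]\|$ is the least $n$ such that $[F]$ is represented by a signed sum of $n$ cubes.

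### 2.3 A classifying space for colorings

Let $\mathbf X=(X,G,\epsilon)$ be an augmented quandle. Choose a point $x_i$ in each $G^\pm$-orbit, let $P_i\subset G^\pm$ be its stabilizer, and put $m_i=\epsilon(x_i)\in P_i$. Let $w:P_i\to\{\pm1\}$ be the second projection, taken to be trivial in the co-oriented setting. Since $p^{-1}m_ip=m_i^{w(p)}$ for $p\in P_i$, we can form the Lie group
$$H_i=(P_i\ltimes_w\mathbb R)/\langle(m_i,-1)\rangle .$$
The homomorphism $(p,t)\mapsto(w(p),\,t \bmod 1)$ from $H_i$ to $\{\pm1\}\ltimes\mathbb R/\mathbb Z=O(2)$ defines a plane bundle $\lambda_i$ over $BH_i$. The group $H_i$ acts transitively on the unit circle with stabilizer $P_i$, so the circle bundle $S(\lambda_i)$ is a $K(P_i,1)$. We attach the disk bundles to $K(G,1)$ by the maps induced by $P_i\to G$, and put
$$Y_{\mathbf X}=K(G,1)\cup\bigsqcup_i D(\lambda_i).$$
Similar spaces classify branched coverings [Bra, EVW], and a framed variant deloops a covering of the rack space [N2].

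**Lemma 2.1.** *For closed $M$, the cobordism classes of $\mathbf X$-colored surfaces in $M$ correspond bijectively to the free homotopy classes $[M,Y_{\mathbf X}]$.*

*Proof.* Describe a coloring of $W$ by $(\widetilde E,\sigma)$, and put $Z_i=\sigma^{-1}(x_i)$. This is a principal $P_i$-bundle over the normal circle bundle of a union $W_i$ of components of $W$. Rotation of frames, in the appropriate direction, lifts to a flow on $Z_i$ whose time-one map is the action of $m_i$. An element $p\in P_i$ preserves or reverses the flow according to $w(p)$. Hence $H_i$ acts on $Z_i$, freely and transitively on each fiber over $W_i$. The associated plane bundle is the normal bundle of $W_i$.

Conversely, the $Z_i$ determine $\sigma$ by equivariance. A coloring therefore amounts to a $G$-bundle on $E$, $H_i$-structures $Z_i$ on the normal bundle, and identifications of the $G$-bundle with $Z_i\times_{P_i}G$ over the circle bundles. These are exactly the data pulled back by a map to $Y_{\mathbf X}$ that is transverse to the zero sections. Classifying maps of bundles exist and are unique up to homotopy, also relative to a subcomplex. The Pontryagin–Thom construction for $M$ and $M\times I$ now gives the bijection. □

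We denote the map of a colored surface $(F,c)$ by $f_{F,c}:M\to Y_{\mathbf X}$. Through the lemma, $\mathrm{Aut}(\mathbf X)$ acts on $[M,Y_{\mathbf X}]$.

## 3 Results on stable isotopy

### 3.1 Linked surfaces in the 4-sphere

**Theorem 3.1.** *Two linked surfaces $F,F'$ are stably isotopic if and only if there is a quandle isomorphism $\theta:Q(F)\to Q(F')$ with $\theta_*\xi(F)=\xi(F')$. Furthermore, for every finitely presented quandle $X$ and every $\xi\in\pi_3^Q(BX)$, the pair $(X,\xi)$ is isomorphic to $(Q(F),\xi(F))$ for some linked surface $F$.*

We prove this in §5.1. The stable isotopy classes with knot quandle $X$ are thus the orbits of $\mathrm{Aut}(X)$ on $\pi_3^Q(BX)$. By [N1, Theorem 3.1], there are finitely many if $X$ is finite and connected.

Recall that a *ribbon surface* is obtained from a trivial link of 2-spheres by surgery along 1-handles.

**Corollary 3.2.** *Let $F,F'$ be linked surfaces.*

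(i) *$F$ is stably isotopic to a ribbon surface if and only if $\xi(F)=0$.*

(ii) *Suppose $Q(F)$ and $Q(F')$ are finite. Then $F$ and $F'$ are stably isotopic if and only if $\Xi_X(F)=\Xi_X(F')$ for every finite quandle $X$.*

*Proof.* (i) By Lemma 4.1 below, a ribbon surface with its identity coloring is cobordant to the empty surface. Its class is therefore zero, by Proposition 5.1. Conversely, Lemma 4.1 turns a finite presentation of $Q(F)$ into a ribbon surface with that quandle, using a sphere for each generator and a 1-handle for each relation. If $\xi(F)=0$, Theorem 3.1 applies to $F$ and this surface.

(ii) Necessity follows from Theorem 3.1. For sufficiency, let $\Xi_X^s$ be the part of the sum $\Xi_X$ that comes from surjective colorings. Then $\Xi_X$ is the sum of the images of the $\Xi^s_{X'}$ over all subquandles $X'\subset X$. By induction on $|X|$, we obtain $\Xi^s_X(F)=\Xi^s_X(F')$. Taking $X=Q(F')$ gives a surjection $\theta:Q(F)\to Q(F')$ with $\theta_*\xi(F)=\xi(F')$. By symmetry the two quandles have the same order, so $\theta$ is an isomorphism. □

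The *stable triple point number* $t_{\mathrm{st}}(F)$ is the least number of triple points in a diagram of a surface stably isotopic to $F$. An unknotted torus can be added to a diagram without creating triple points. Hence $t_{\mathrm{st}}(F)$ is the ordinary triple point number of $F$ after enough tori have been added to each component.

**Theorem 3.3.** *For every linked surface $F$, we have $t_{\mathrm{st}}(F)=\|[F]\|$.*

We prove this in §5.2. It identifies what the generalized cocycle invariants [CEGS] obstruct.

**Corollary 3.4.** *A linked surface $F$ is stably isotopic to one with a diagram free of triple points if and only if every quandle 3-cocycle, of every quandle and with any local coefficients, evaluates to zero on every coloring of $F$.*

*Proof.* Each evaluation factors through $[F]$, so all vanish if $[F]=0$. If $[F]\neq0$, some homomorphism $H_3^Q(Q(F);\mathbb Z[G])\to\mathbb Q/\mathbb Z$ is nonzero on it. Since $\mathbb Q/\mathbb Z$ is injective, this homomorphism comes from a 3-cocycle with local coefficients in $\mathrm{Hom}(\mathbb Z[G],\mathbb Q/\mathbb Z)$. Now apply Theorem 3.3. □

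### 3.2 Surfaces in arbitrary 4-manifolds

The next two theorems hold in both settings, and are proved in §6. A map is *2-connected* if it is bijective on $\pi_1$ and surjective on $\pi_2$.

**Theorem 3.5.** *Let $M$ be closed, and let $\mathbf X$ be an augmented quandle of finite type. Sending $F$ to $f_{F,c}$, for any bijective coloring $c$, gives a bijection*
$$\frac{\{\text{surfaces }F\subset M\text{ with }\mathbf Q(F)\cong\mathbf X\}}{\text{stable isotopy}}\ \longrightarrow\ \frac{\{f\in[M,Y_{\mathbf X}]\mid f\text{ is 2-connected}\}}{\mathrm{Aut}(\mathbf X)} .$$

**Theorem 3.6.** *Let $F_0,F_1$ be surfaces in a compact 4-manifold $M$. Suppose that $\phi(F_1)=F_0$ for a homeomorphism $\phi$ of $M$ that is homotopic to the identity relative to $\partial M$. Then $F_0$ and $F_1$ are stably isotopic. In particular, topologically ambient isotopic surfaces are stably isotopic.*

In the co-oriented setting, $\phi$ is required to preserve the co-orientations. Some hypothesis on $\phi$ is needed: Galvin and Kasprowski [GK] found topologically equivalent embeddings that remain smoothly inequivalent after all stabilizations. By Guth [Gut], the number of tori is unbounded already for disks in $D^4$. In $S^4$, every orientation-preserving homeomorphism satisfies the hypothesis, so $\xi(F)$ and $t_{\mathrm{st}}(F)$ are topological invariants.

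We now compute an example. Let $n>1$ be odd, and let $F_{n,q}$ be the 2-twist spin of the two-bridge knot whose double branched covering is $L(n,q)$. By [Zee], it is fibered by the punctured $L(n,q)$, and the monodromy acts on $\pi_1$ by $-1$. We orient $F_{n,q}$ as the boundary of this fiber. Its quandle is the dihedral quandle $D_n$.

**Corollary 3.7.** *The stable isotopy classes of linked surfaces with knot quandle $D_n$ correspond to the elements of $\mathbb Z/n$ modulo multiplication by squares of units. The 2-knots $F_{n,q}$ and $F_{n,q'}$ are stably isotopic if and only if $qq'$ is a square modulo $n$. In particular, $F_{7,1}$ and $F_{7,2}$ are stably isotopic, although they are not isotopic.*

*Proof.* Here $G=\mathbb Z/n\rtimes\langle m\rangle$, $P_1=\langle m\rangle$ and $H_1=\mathbb R$. Thus $Y=Y_{\mathbf X}$ is $K(G,1)$ with a 2-cell attached along $m$. It is 2-connected, because it receives a 2-connected map from $S^4$. The Wang sequence gives $H_3(Y)\cong\mathbb Z/n$ and $H_4(Y)\cong H_3(\mathbb Z/n)$. As $n$ is odd, Whitehead's exact sequence [Whi]
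$$H_3(Y)\otimes\mathbb Z/2\longrightarrow\pi_4(Y)\longrightarrow H_4(Y)\longrightarrow0$$
shows that $[S^4,Y]\cong H_3(\mathbb Z/n)\cong\mathbb Z/n$.

Up to conjugation, an automorphism of $\mathbf X$ fixes $m$ and multiplies $\mathbb Z/n$ by an arbitrary unit $u$. It acts on $H_3(\mathbb Z/n)$ by $u^2$, which proves the first assertion. The Wang boundary sends the fundamental class of the exterior of $F_{n,q}$ to that of the fiber. The invariant of $F_{n,q}$ is therefore the image of $[L(n,q)]$ in $H_3(\mathbb Z/n)$. Up to squares of units, this is $q$ times the image of $[L(n,1)]$, which proves the second assertion.

Finally, $2\equiv3^2 \pmod 7$. An isotopy between $F_{7,1}$ and $F_{7,2}$ would give a diffeomorphism $L(7,1)\times\mathbb R\cong L(7,2)\times\mathbb R$ between the infinite cyclic coverings of the manifolds obtained by surgery. The two lens spaces would then be h-cobordant. This is impossible, since h-cobordant lens spaces are isometric [AB, §7]. □

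**Remark 3.8.** Consequently, $F\#T\cong F'\#T$ does not imply $F\cong F'$ for oriented knotted surfaces in $S^4$. This is incompatible with the cancellation statement in the preprint [Kaw, §2].

## 4 A criterion for stable isotopy

All the results above rest on Theorem 4.3. We first describe how colorings behave under elementary cobordisms.

### 4.1 Births and 1-handles

Let $L\subset M$ be a surface. A *birth* adds to $L$ the boundary of a 3-ball $\Delta\subset\operatorname{int}M\setminus L$. A *1-handle* is an embedded $h=I\times D^2\subset\operatorname{int}M$ that meets $L$ in $\partial I\times D^2$. We write $L+h$ for the surface obtained by replacing these two disks with $I\times\partial D^2$.

Let $\gamma$ be the core of $h$, and let $v$ be a unit normal field of $h$ along $\gamma$. The pair $(\gamma,v)$ determines $h$ up to isotopy. We regard
$$\varphi_0=(\gamma'(0),v(0)),\qquad \varphi_1=(-\gamma'(1),v(1))$$
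as normal frames of $L$; in the co-oriented setting both are required to be positive. Join them along $\gamma$ to its midpoint, and from there by a common path to the base point. The resulting nooses $x,y\in Q(L)$ are the *ends* of $h$. They are defined up to order and the diagonal action of $G(L)^\pm$. Every pair of nooses occurs in this way, because a generic path is embedded and $v$ is a section of an $S^2$-bundle over an interval.

**Lemma 4.1.** *Let $L'$ be obtained from $L$ by a birth or a 1-handle, and let $W\subset M\times I$ be the trace. Then $\mathbf Q(L')\to\mathbf Q(W)$ is an isomorphism, so there is a natural morphism $\mathbf Q(L)\to\mathbf Q(L')$.*

(i) *For a birth, this morphism freely adjoins a noose $u$ of the new sphere whose path misses $\Delta$.*

(ii) *For a 1-handle with ends $x,y$, it is the quotient by the relation $x=y$.*

*Proof.* Choose a 4-ball $B$ around $\Delta$ or $h$, outside which $W$ is a product. In both cases $W\cap(B\times I)$ is an unknotted 3-ball, and $L'\cap B$ is an unknotted sphere or annulus. Their augmented quandles are free on one generator, with group $\mathbb Z$, and inclusion identifies them.

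In case (i), $L\cap B$ is empty. In case (ii), $L\cap B$ is a pair of parallel disks and $L\cap\partial B$ is a trivial link. Both have the free augmented quandle on $x,y$, and both generators map to the generator for $L'\cap B$. The van Kampen theorem gives the assertions. □

The next lemma is due to Boyle [Boy], and to Kamada [Kam] for non-orientable surfaces. We include the proof, since we need it in any $M$.

**Lemma 4.2.** *If the ends of $h$ are equal in $Q(L)$, then $L+h$ is isotopic to a trivial stabilization of $L$.*

*Proof.* Equality of the ends means that $(\varphi_0,\gamma,\varphi_1)$ is homotopic to $(\varphi_0,\text{constant},\varphi_0)$, through triples consisting of two frames and a path in the exterior between them. The same holds for a small standard handle $h_0$ near $\varphi_0$, for which $L+h_0=L\#T$. So the two cores are homotopic, together with their end frames.

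In a generic one-parameter family, two points of a surface do not meet, and an arc in a 4-manifold stays embedded. We may therefore take the homotopy to be an isotopy. Since $S^2$ is simply connected, the field $v$ is determined up to homotopy by its end values. Hence $h$ is isotopic to $h_0$ through 1-handles on $L$. □

A 1-handle on a colored surface is *monochromatic* if its ends have the same color. The two lemmas yield the following facts.

**(H1)** A coloring extends over the trace of a birth, with any prescribed color on $u$. It extends over the trace of a 1-handle if and only if the handle is monochromatic, and this extension is unique.

**(H2)** If the coloring of $L$ is bijective and $h$ is monochromatic, then $L+h$ is isotopic to a trivial stabilization of $L$, and its coloring is again bijective.

Indeed, in (H2) the ends of $h$ are already equal in $Q(L)$.

### 4.2 The criterion

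**Theorem 4.3.** *Two surfaces $F_0,F_1\subset M$ are stably isotopic if and only if some cobordism between them has a coloring that is bijective on both ends.*

*Proof.* Consider the trace of an isotopy, or of the addition of an unknotted torus. The inclusion of either end induces an isomorphism on $\mathbf Q$, by Lemma 4.1. Gluing such traces proves necessity.

Conversely, let $W$ be a cobordism with such a coloring $c$. After an isotopy of $W$ relative to its boundary, the height $W\to I$ is a Morse function whose critical points appear in order of increasing index. This is the rearrangement theorem of embedded Morse theory in codimension two (see [BP], and its use in [BS]). Let $L$ be a level between the critical points of indices 1 and 2, with the coloring induced by $c$. After an isotopy of $F_0$, the lower half of $W$ is the trace of births followed by disjoint 1-handles:
$$L=(F_0\sqcup U_1\sqcup\dots\sqcup U_k)+h_1+\dots+h_n .$$
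Here $U_j=\partial\Delta_j$, and the balls $\Delta_j$ are disjoint from each other and from $F_0$. The handles $h_i$ may pass through the balls. They are monochromatic by (H1). Read from the top, the upper half of $W$ gives a description of the same kind of $L$, starting from $F_1$. We abbreviate the unions of the $U_j$ and of the $h_i$ by $U$ and $h$.

We claim that there is a system $a$ of disjoint monochromatic 1-handles on $L$ such that $L+a$ is isotopic to a trivial stabilization of $F_0$ and has a bijective coloring.

Choose a noose $u_j$ of $U_j$ whose first vector points away from $\Delta_j$ and whose path misses all the balls. Since the coloring of $F_0$ is surjective, there is a noose $y_j$ of $F_0$ with $c(y_j)=c(u_j)$. Its path can also be taken to miss the balls, because they shrink to points in the complement of $F_0$. Join the two paths to obtain a 1-handle $a_j$ with ends $u_j,y_j$, which meets the balls only in its foot on $U_j$. By general position of the cores, and after making all handles thin, the $a_j$ and the $h_i$ are mutually disjoint. Let $a$ be the union of the $a_j$.

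The sets $a_j\cup\Delta_j$ are disjoint 3-balls, each meeting $F_0$ in a disk of its boundary. Hence
$$F_0'=(F_0\sqcup U)+a$$
is isotopic to $F_0$. By Lemma 4.1, $\mathbf Q(F_0')$ is obtained from $\mathbf Q(F_0)$ by adjoining the $u_j$ and imposing $u_j=y_j$. So the coloring of $F_0'$ is bijective. We now attach the handles in the other order:
$$L+a=F_0'+h_1+\dots+h_n .$$
Each $h_i$ is still monochromatic, and $n$ applications of (H2) prove the claim.

In the same way, there is a system $b$ of monochromatic 1-handles on $L$ such that $L+b$ is isotopic to a trivial stabilization of $F_1$ and has a bijective coloring. We may take $a$ and $b$ to be disjoint. By (H2), the surface $L+a+b$ is isotopic to a trivial stabilization of $L+a$, and also to one of $L+b$. Thus $F_0$ and $F_1$ are stably isotopic. □

## 5 Proofs of Theorems 3.1 and 3.3

To apply Theorem 4.3 in $S^4$, we identify the quandle homotopy invariant with the colored cobordism class. The following is an unframed version of the classification theorem of [FRS].

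**Proposition 5.1.** *Two $X$-colored linked surfaces $(F,c)$ and $(F',c')$ are cobordant if and only if $\Xi(F,c)=\Xi(F',c')$. Every element of $\pi_3^Q(BX)$ has the form $\Xi(F,c)$.*

*Proof.* The last assertion follows from (T) with $V=S^3$.

Let $W$ be a colored cobordism. By general position, we may assume that $W\subset S^3\times\mathbb R\times I$, that the height $W\to I$ is Morse, and that each critical point is neither a multiple point nor a singular point of the projection to $S^3\times I$. Between critical levels, the class $\Xi$ is constant by isotopy invariance. The diagrams just below and above a critical point differ, up to isotopy, only in a small ball. There they have no double points and carry a single color $a$. The two maps to $B^QX$ thus agree outside the ball, and both send the ball into the circle labeled $a$. They are homotopic, since $\pi_3(S^1)=0$.

Conversely, let $H:S^3\times I\to B^QX$ be a homotopy between the maps of two colored diagrams. Make $H$ transverse to the centers of the branch 4-cells, and expand small disks around these centers to the whole cells. The preimage of these cells is then a finite union of balls, each mapped by a characteristic map. On the boundary of each ball, $H$ is given by the colored diagram of a Roseman move.

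Remove the balls, and treat the branch 3-cells in the same way, relative to the boundary. Their preimage becomes a tube $\Gamma\times D^3$, with every $D^3$-fiber mapped by a characteristic map. Here $\Gamma$ is a 1-manifold whose endpoints are the branch points of the boundary diagrams. After removing the tube, we are left with a compact manifold $V$ mapped into $BX$. On $\partial V$ this map is given by a colored diagram without branch points. By (T), the diagram extends over $V$.

Fill in the tube with the product of $\Gamma$ and a Whitney umbrella, and fill in the balls with the traces of the Roseman moves. We obtain a colored diagram in $S^3\times I$ that extends the two given ones. It lifts locally to an embedding in $S^3\times\mathbb R\times I$. The conditions on the height function are convex, so a partition of unity gives a global lift. This lift is the required colored cobordism. □

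### 5.1 Proof of Theorem 3.1

We prepare one more lemma.

**Lemma 5.2.** *Let $X$ be a finitely presented quandle. Every $X$-colored linked surface $(L,c)$ is cobordant to one with a bijective coloring. If $L$ has a diagram with $n$ triple points, the new surface can be chosen to have such a diagram as well.*

*Proof.* By (H1), we can perform finitely many births, colored by generators of $X$, to make $c$ surjective. Since $Q(L)$ is finitely generated and $X$ is finitely presented, $X$ is then the quotient of $Q(L)$ by finitely many relations $x_j=y_j$. Attach 1-handles with ends $x_j,y_j$. By Lemma 4.1, the resulting coloring is a quandle isomorphism. It is also an isomorphism on groups, as these are the associated groups.

For the second assertion, draw the births as small spheres disjoint from the diagram. For each handle in turn, place its feet at regular points of the diagram. Rotate the two end frames, dragging the paths along, until their second vectors point upward in the direction of projection. This does not change the ends as elements of $Q(L)$. A generic core projects to an embedded arc that crosses the sheets transversely at regular points. Take $v$ to point upward along the whole core. A thin handle then projects homeomorphically onto a tube around the arc, and the surgery creates only double circles. □

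*Proof of Theorem 3.1.* If $F$ and $F'$ are stably isotopic, Theorem 4.3 gives cobordant bijective colorings $c,c'$. By Proposition 5.1, $c_*\xi(F)=c'_*\xi(F')$, so we can take $\theta=(c')^{-1}c$.

Conversely, given $\theta$, we have $\Xi(F,\theta)=\Xi(F',\mathrm{id})$. These two colored surfaces are cobordant by Proposition 5.1. Both colorings are bijective, so Theorem 4.3 shows that $F$ and $F'$ are stably isotopic.

Finally, given $(X,\xi)$, Proposition 5.1 and Lemma 5.2 provide a surface $F$ with a bijective coloring $c$ such that $c_*\xi(F)=\xi$. □

### 5.2 Proof of Theorem 3.3

*Proof.* By Theorem 3.1, the length $\|[F]\|$ is an invariant of stable isotopy. A diagram with $n$ triple points gives a representing cycle with at most $n$ terms. Hence $t_{\mathrm{st}}(F)\ge\|[F]\|$.

For the reverse inequality, put $X=Q(F)$. Let $z$ be a signed sum of $n=\|[F]\|$ non-degenerate cubes that represents $[F]$. A diagram of $F$ gives a map $f:S^3\to\widetilde B^{(3)}$ into the 3-skeleton. Let $\zeta$ be its cellular cycle, so that $\kappa(\zeta)$ is homologous to $z$.

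Subtracting boundaries of 4-cubes, we can change $\zeta$ into $z$ plus a combination of degenerate cubes and branch 3-cells. Modulo branch 3-cells, each degenerate 3-cube is, up to sign, the boundary of a branch 4-cell. Therefore $\zeta$ is homologous in $\widetilde B$ to $z+\beta$, where $\beta$ involves only branch 3-cells. Add to $f$ the corresponding combination of attaching maps of 4-cells. This gives a map $f':S^3\to\widetilde B^{(3)}$ that is homotopic to $f$ in $\widetilde B$ and has cellular cycle $z+\beta$.

Let $A$ be the union of the 2-skeleton of $\widetilde B$ and the branch 3-cells. It is simply connected. By the relative Hurewicz theorem, $\pi_3(\widetilde B^{(3)},A)$ is free abelian on the 3-cubes, and the class of $f'$ in it is $z$. After a homotopy, $f'$ therefore maps $n$ disjoint cubes in $S^3$ by characteristic maps, and maps their complement into $A$.

Project to $B^QX$. As in Proposition 5.1, arrange that the preimage of the branch 3-cells consists of balls mapped by characteristic maps. The complement of the cubes and balls is mapped into the 2-skeleton of $BX$. By (T), after a homotopy the map there is given by a diagram without triple points. Fill in a triple point for each cube and a branch point for each ball. We obtain a diagram, with exactly $n$ triple points, of a colored surface $(L,c)$ with $\Xi(L,c)=\xi(F)$.

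By Lemma 5.2, we may assume that $c$ is bijective. Then $L$ is stably isotopic to $F$ by Theorem 3.1, and so $t_{\mathrm{st}}(F)\le n$. □

## 6 Proofs of Theorems 3.5 and 3.6

### 6.1 Proof of Theorem 3.5

*Proof.* By Lemma 2.1 and Theorem 4.3, the assignment is a well-defined injection into $[M,Y]/\mathrm{Aut}(\mathbf X)$, where $Y=Y_{\mathbf X}$. It remains to show that a colored surface $(L,c)$ is cobordant to one with a bijective coloring exactly when $f=f_{L,c}$ is 2-connected.

Put $A(X)=\mathrm{As}(X)$ in the co-oriented setting. In the unoriented setting, let $A(X)$ be its quotient by the relations $e_{\bar x}=e_x^{-1}$. Let $E$ be the exterior of $L$. Sending a noose to its meridian disk gives isomorphisms
$$A(Q(L))\cong\pi_2(M,E),\qquad A(X)\cong\pi_2(Y,K(G,1))$$
(cf. [FR, §3]). For the second, note that the nooses of the zero sections in $Y$ form the set $\bigsqcup_iP_i\backslash G^\pm=X$. In both cases the defining relations hold by the usual conjugation formula in a relative $\pi_2$. A transverse disk is a product of meridian disks, which gives surjectivity. A transverse homotopy gives a colored tangle in $D^2\times I$, and its crossings and extrema change this product only by the defining relations, which gives injectivity.

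Thus $f$ induces a commutative diagram with exact rows:
$$\begin{array}{ccccccccccc}
&&\pi_2(M)&\to&A(Q(L))&\to&G(L)&\to&\pi_1(M)&\to&1\\
&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
1&\to&\pi_2(Y)&\to&A(X)&\to&G&\to&\pi_1(Y)&\to&1 .
\end{array}$$
If $c$ is bijective, the two middle arrows are isomorphisms. Hence $f$ is 2-connected.

Conversely, suppose that $f$ is 2-connected. We modify $(L,c)$ by births and monochromatic 1-handles in three steps. These do not change the homotopy class of $f$.

*Step 1: making $c$ surjective.* The group $G$ is finitely generated, and $f$ is surjective on $\pi_1$. Hence $G$ is generated by $c(G(L))$ and finitely many elements $\epsilon(x)$. Perform births with these colors $x$, and with the orbit representatives $x_i$ of §2.3. Then $c$ maps onto $G$ and meets every orbit, so it maps onto $X$.

*Step 2: making $G(L)\to G$ injective.* Since $G$ is finitely presented, the kernel is normally generated by finitely many elements. Let $g$ be one of them. As $f$ is injective on $\pi_1$, the element $g$ lifts to some $\tilde g\in A(Q(L))$. The image of $\tilde g$ in $A(X)$ lies in $\pi_2(Y)$. As $f$ is surjective on $\pi_2$, we can choose the lift so that this image is trivial.

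Because $Q(L)\to X$ is onto, $A(X)$ is the quotient of $A(Q(L))$ by the relations $e_y=e_{y'}$ with $c(y)=c(y')$. Finitely many of these relations kill $\tilde g$. Attaching 1-handles with the corresponding ends $y,y'$ kills $g$. After doing so for each $g$, we have $G(L)\cong G$.

*Step 3: making $Q(L)\to X$ injective.* Choose $q_i\in Q(L)$ with $c(q_i)=x_i$. Each of the finitely many orbits of $Q(L)$ contains an element $q$ with $c(q)=x_i$ for some $i$; attach a 1-handle with ends $q,q_i$. Next, for each $p$ in a finite generating set of $P_i$, attach a 1-handle with ends $q_ip,q_i$. All these handles are monochromatic, so the group remains $G$. Now the $q_i$ represent all the orbits, and the stabilizer of $q_i$ is $P_i$. Hence $c$ is bijective. □

### 6.2 Proof of Theorem 3.6

After a small smooth isotopy and the addition of an external collar, we may assume that both surfaces are products in a collar of $\partial M$, and that $\phi$ and its homotopy to the identity are the identity there. We first replace $\phi$ by a smooth map.

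**Lemma 6.1.** *The homeomorphism $\phi$ is homotopic, relative to a collar of $\partial M$, to a smooth map $\psi$ transverse to $F_0$ such that $\psi^{-1}(F_0)=F_1$ and $\psi_*:\mathbf Q(F_1)\to\mathbf Q(F_0)$ is an isomorphism.*

*Proof.* Identify open tubular neighborhoods with Euclidean normal bundles $p_i:\nu_i\to F_i$, in the same way over the collar. Choose $r>0$ such that $\phi$ maps the disk bundle $D_{2r}(\nu_1)$ into $\nu_0$. We deform the restriction of $\phi$ to $D_r(\nu_1)$ in three steps. Each step leaves the map unchanged on $F_1$ and over the collar, and keeps the preimage of $F_0$ equal to $F_1$.

First, the maps $v\mapsto p_0\phi(sv)$, for $0\le s\le1$, form a homotopy between $\phi p_1$ and $p_0\phi$. Covering it by linear isometries of the fibers deforms $\phi$ to a fiber-preserving map over $\phi|_{F_1}$.

Second, the Alexander trick makes the map on each fiber the cone on its restriction to the circle of radius $r$. A rescaling then makes it preserve norms.

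Third, each of these circle maps has degree $\pm1$. Indeed, a meridian generates the local first homology of the complement, which a homeomorphism of pairs preserves. Write the circle map as $t\mapsto\pm t+\alpha(t)$ with $\alpha$ periodic, and deform $\alpha$ linearly to its mean value. This deformation does not depend on the orthonormal coordinates chosen in the two fibers. It ends with a linear isometry on each fiber.

Extend the whole deformation to $M$ with support in $D_{2r}(\nu_1)$, using homotopy extension for maps into $\nu_0\setminus F_0$. Then approximate the bundle map by a smooth bundle map, and the map on the exterior by a smooth map into $M\setminus F_0$. The resulting map $\psi$ is transverse to $F_0$, with preimage $F_1$.

On the complements, $\psi$ is homotopic to $\phi$. On the frame bundles, it is a bundle map covering a homotopy equivalence. So it is a homotopy equivalence in both places. Since $Q(F_i)$ is the set of components of the homotopy fiber of $\mathrm{Fr}(F_i)\to M\setminus F_i$, the morphism $\psi_*$ is an isomorphism. □

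*Proof of Theorem 3.6.* Choose a smooth homotopy $\Psi:M\times I\to M$ from the identity to $\psi$ that is the projection near $\partial M\times I$ and sends $\operatorname{int}M\times I$ into $\operatorname{int}M$. Perturb it, relative to the boundary, to be transverse to $F_0$. Then $W=\Psi^{-1}(F_0)$ is a cobordism from $F_0$ to $F_1$, and $\Psi$ induces a coloring $\mathbf Q(W)\to\mathbf Q(F_0)$. Its restrictions to the two ends are the identity and $\psi_*$, which are both bijective. Theorem 4.3 completes the proof. □
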